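\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\bA}{\mathbb A}\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
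\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Ray class groups at the prime $2$]{Ray class groups of quadratic number fields at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartel and Pagano have proposed a heuristic for the odd part of Arakelov ray class groups of quadratic fields, and have deduced from it equidistribution statements for ray class groups and units. We prove the analogue of their heuristic at the prime $2$, unconditionally, for real and imaginary fields and for every rational modulus. This determines the distribution of the $2$-part of the ray class group sequence, and of the subgroup generated by the $2$-part of the fundamental unit modulo an integer.
\end{abstract}

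\maketitle
\tableofcontents

\section{Introduction}
\subsection{Ray class groups}
In \cite{BP} Bartel and Pagano proposed a model for the ray class groups of quadratic fields at finite sets of odd primes, extending the model of Pagano and Sofos \cite{PS} for imaginary fields. Their main theorem \cite[\S1.4]{BP} assumes the model. It deduces the Cohen--Lenstra heuristic \cite{CL}, the equidistribution of the fundamental unit modulo an integer, its independence from the class group, and the equidistribution of the ray class group sequence in an $\Ext$-group.

Much less is known unconditionally. Varma \cite{Varma} found the average size of the $3$-torsion of ray class groups, and Lecouturier and Maire \cite{LM} have proved indivisibility results at larger primes. At the prime $2$, which \cite{BP} excludes, Pagano and Sofos \cite{PS} formulated a model for imaginary fields and odd moduli, and confirmed it for $4$-ranks. Li, Ouyang and Xu \cite{LOX} obtained a related $4$-rank density for imaginary fields, allowing ramification at $2$. For the trivial modulus, Gerth's conjecture \cite{Gerth} on $2\Cl_F$ was proved by Fouvry and Kl\"uners \cite{FK} for $4$-ranks, and by Smith \cite{Smith1,Smith2} in full.

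In this paper we determine the distribution of the whole $2$-part of the ray class group sequence, for both signatures and all rational moduli, with no unproved hypothesis.

\subsection{The principal genus}\label{sec:genus}
Fix a positive integer $m$ and a sign, $-$ for imaginary fields and $+$ for real fields. Let $\fm=(m,\fm_\infty)$, where $\fm_\infty$ is empty or, for real fields, consists of both real places. For a quadratic field $F$, let $D_F$ be its discriminant and $g$ its non-trivial automorphism. Let $\bA_F^1$ be the group of id\`eles of absolute value $1$, let $\cK$ be its maximal compact subgroup, and let $\cK(\fm)$ be the kernel of the reduction map $\cK\to(\cO_F/m)^\times\times\{\pm1\}^{\fm_\infty}$. In id\`elic terms, the Arakelov ray class group of \cite{BP} is
\[
\Pic^0_F(\fm)=\bA_F^1/F^\times\cK(\fm).
\]
It is a compact Lie group whose group of components is the ray class group $\Cl_F(\fm)$. The trivial modulus is omitted from the notation.

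For each prime $p\mid m$ fix a quadratic \'etale $\Q_p$-algebra $A_p$. Let $A=\prod_{p\mid m}A_p$, with maximal order $\cO_A$, and put
\[
R=\cO_A/m,\qquad U_R=\big(R^\times\times\{\pm1\}^{\fm_\infty}\big)/\langle-1\rangle .
\]
Here $g$ acts non-trivially on each $A_p$ and swaps the real places. Let $\cF_X^\pm(A)$ be the set of pairs $(F,\iota)$, where $F$ is a quadratic field of the given sign such that $4<|D_F|\le X$ and $D_F$ has a prime factor congruent to $3$ modulo $4$, and $\iota\colon A\to\prod_{p\mid m}F\otimes\Q_p$ is an isomorphism of algebras. The fields that this leaves out on account of their discriminant have density $0$. For $(F,\iota)\in\cF^\pm_X(A)$, with the real places labelled in any way, we have the exact sequence
\begin{equation}\label{eq:ara}
0\to U_R\to\Pic^0_F(\fm)\to\Pic^0_F\to0 .
\end{equation}

By genus theory, the $2^\infty$-torsion of \eqref{eq:ara} has no limiting distribution. Following Gerth, we pass to the principal genus, that is, to the image of $1-g$. Let $U$ be the $2$-Sylow subgroup of the image in $U_R$ of
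\[
\{a\in\cO_A^\times\times\{\pm1\}^{\fm_\infty}: a\cdot ga=1\}.
\]
Write $C(2^\infty)$ for the $2^\infty$-torsion subgroup of an abelian group $C$. We will see in Section \ref{sec:ideles} that \eqref{eq:ara} restricts to an exact sequence
\[
\Theta_F\colon\quad 0\to U\to(1-g)\Pic^0_F(\fm)(2^\infty)\to2\Pic^0_F(2^\infty)\to0,
\]
on which $g$ acts by $-1$. At an odd prime, the same operation merely removes from \eqref{eq:ara} a direct summand that does not depend on $F$.

\subsection{The main theorem}
Consider exact sequences $\Theta\colon0\to U\to B\to C\to0$ of compact abelian groups in which $C$ is a finite $2$-group (sign $-$), or the product of $\R/\Z$ and a finite $2$-group (sign $+$). Isomorphisms of such sequences are required to be the identity on $U$. As in \cite{BP}, give each isomorphism class a probability proportional to $1/\#\Aut\Theta$; we will see that the total weight is finite. Let $\cG^\pm$ be the set of isomorphism classes of the sequences $\Theta(2^\infty)$ of discrete groups. Let $\bP^\pm$ be the resulting probability measure on $\cG^\pm$, and $\bE^\pm$ the expected value.

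\begin{theorem}\label{thm:main}
Let $f$ be a complex-valued function on $\cG^\pm$. Suppose that there is an $N$ such that $|f(\Theta)|\le N\cdot(\#C[2])^N$ for all $\Theta$, where $C$ is the right hand term of $\Theta$. Then
\[
\lim_{X\to\infty}\frac{\sum_{(F,\iota)\in\cF^\pm_X(A)}f(\Theta_F)}{\#\cF^\pm_X(A)}=\bE^\pm(f).
\]
\end{theorem}

In passing to the principal genus one forgets only the $2$-rank of the class group. Let $U_0$ be the $2$-Sylow subgroup of the image of $(\Z/m)^\times\times\{1\}$ in $U_R$.

\begin{theorem}\label{thm:whole}
For a set of pairs $(F,\iota)$ of density $1$, the $2^\infty$-torsion of \eqref{eq:ara} is determined, as a sequence of Galois modules, by $\Theta_F$ and the $2$-rank of $\Cl_F$. Raising the $2$-rank by one adds a direct summand $\Z/2$ to the last two terms. Moreover $2\Pic^0_F(\fm)(2^\infty)$, as an extension of $2\Pic^0_F(2^\infty)$, is the pushout of $\Theta_F$ along $U\to U+U_0$.
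\end{theorem}

\subsection{Consequences for ray class groups and units}
For a real field $F$ in our family, a fundamental unit has norm $1$. Let $K_F\subset U$ be the subgroup generated by the $2$-primary component of its image in $U_R$. For imaginary $F$ put $K_F=0$. The next result is the unconditional counterpart at $2$ of the main theorem of \cite{BP}. Densities are taken in $\cF^\pm_X(A)$ as $X\to\infty$.

\begin{theorem}\label{thm:cons}
Put $u=0$ for the sign $-$ and $u=1$ for the sign $+$. Let $C_0$ be a finite abelian $2$-group, and let $K\subset U$ be a cyclic subgroup, with $K=0$ if $u=0$.
\begin{enumerate}[leftmargin=*]
\item The density of the fields with $2\Cl_F(2^\infty)\cong C_0$ is
\[
\frac{\prod_{i>u}(1-2^{-i})}{(\#C_0)^u\cdot\#\Aut C_0}.
\]
\item For real fields, $K_F$ is distributed as the subgroup generated by a uniformly random element of $U$.
\item The distributions of $2\Cl_F(2^\infty)$ and of $K_F$ are independent.
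\item As $(F,\iota,\theta)$ runs over the triples in which $K_F=K$ and $\theta$ is an isomorphism $2\Cl_F(2^\infty)\to C_0$, the class of
\[
0\to U/K\to(1-g)\Cl_F(\fm)(2^\infty)\to C_0\to0
\]
is equidistributed in $\Ext^1_\Z(C_0,U/K)$. This holds for both signs.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:units}
\begin{enumerate}[leftmargin=*]
\item Let $p$ be an odd prime, let $\chi\in\{\pm1\}$, and let $2^a\parallel p-\chi$. Among real quadratic fields with $(D_F/p)=\chi$, the order modulo $p$ of the fundamental unit $\epsilon_F>1$ is odd with density $2^{-a}$. For $1\le j\le a$, it is exactly divisible by $2^j$ with density $2^{j-1-a}$.
\item Let $j\ge1$. Among positive square-free $d\equiv2\pmod4$, the least positive solution of $x^2-dy^2=1$ satisfies $2^j\parallel y$ with density $2^{-j}$.
\end{enumerate}
\end{corollary}

\begin{remarks}
\begin{enumerate}[leftmargin=*]
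\item The distribution in Theorem \ref{thm:cons}(1) is Smith's theorem \cite{Smith1,Smith2}. What is new concerns non-trivial moduli. The extension in the last sentence of Theorem \ref{thm:whole} is the object modelled in \cite[\S3]{PS}, so we obtain all $2^j$-ranks where \cite{PS} obtains the $4$-rank.
\item We prove nothing at odd primes, where the heuristic of \cite{BP} contains the Cohen--Lenstra conjecture. We also give no rate of convergence.
\item Theorem \ref{thm:cons}(2) concerns the subgroup generated by the unit, and not the generator. The isomorphism class of $\Theta_F$ records no more, because $\Z_2^\times$ acts on $\Q_2/\Z_2$. If $4U=0$, then the unit itself is equidistributed in $U$, since replacing $\iota$ by $g\iota$ inverts it. In general we leave that question open.
\end{enumerate}
\end{remarks}

\subsection{The method}
In Section \ref{sec:dihedral} we express the moments of $\Theta_F$ as counts of dihedral extensions with prescribed local behaviour. In Section \ref{sec:linear} these become numbers of solutions of a linear system whose coefficients are Fox derivatives of Frobenius elements. Such presentations go back to Koch \cite{Koch} and Morishita \cite{Mor}. Section \ref{sec:two} treats the system modulo $2$, along the lines of Heath-Brown \cite{HB}, Fouvry--Kl\"uners \cite{FK} and Kane \cite{Kane}.

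Section \ref{sec:higher} treats higher powers of $2$. The idea of taking differences over a cube of discriminants until a Frobenius element in a small field remains is Smith's \cite{Smith1,Smith2}; see also \cite{KP}, and the trilinear estimate in \cite{KS}. We do not use the theorems of those papers. We lift the Frobenius elements to a free pro-$2$ group at random, which removes the need to construct governing expansions and leaves the local conditions unrestricted. Section \ref{sec:moments} recovers the distribution from the moments, by the method of Sawin and Wood \cite{SW}.

\subsection{Notation}
We fix embeddings $\overline\Q\to\overline\Q_v$, and hence decomposition groups $G_v\subset G_\Q$. For each odd prime $p$ we fix a Frobenius element $\Fr_p\in G_p$, and an element $\tau_p$ of the inertia group that generates tame inertia. For $a\in\Q^\times$, the character of $\Q(\sqrt a)$ is $\chi_a\colon G_\Q\to\{\pm1\}$, and similarly over $\Q_v$. Hilbert symbols $(a,b)_v$ take values in $\F_2$, and $[a/p]\in\F_2$ is the additive form of the Legendre symbol $(a/p)$. We write $H^\vee=\Hom(H,\R/\Z)$ and $\mathbf e(t)=e^{2\pi it}$.

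Let $r_4(F)$ be the $4$-rank of the narrow class group of $F$. By \cite{FK}, for every $N$ we have
\begin{equation}\label{eq:FK}
\sum_{|D_F|\le X}2^{Nr_4(F)}\ll_NX .
\end{equation}

\section{The principal genus and dihedral extensions}\label{sec:dihedral}
In this section we prove Theorem \ref{thm:whole}, and we reduce the computation of the moments of $\Theta_F$ to a counting problem.

\subsection{Id\`elic description}\label{sec:ideles}
Let $(F,\iota)\in\cF_X^\pm(A)$. Let $T(\bA)$, $T(\Q)$ and $T_v$ be the kernels of the norm to $\Q$ on $\bA_F^\times$, $F^\times$ and $(F\otimes\Q_v)^\times$. Let $T_v^c$ be the maximal compact subgroup of $T_v$, and put $T^c=\prod_vT_v^c=T(\bA)\cap\cK$. We have $T_v\cong\Q_v^\times$ if $v$ splits, and $T_v=T_v^c$ otherwise.

\begin{lemma}\label{lem:ideles}
We have $(1-g)\Pic^0_F(\fm)=T(\bA)/T(\Q)(T^c\cap\cK(\fm))$. This group meets $U_R$ in the image of $T^c$, and its group of components is $(1-g)\Cl_F(\fm)$.
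\end{lemma}
\begin{proof}
By Hilbert 90 we have $T(\bA)=(1-g)\bA_F^\times=(1-g)\bA_F^1$. Suppose that $ak\in T(\bA)$, with $a\in F^\times$ and $k\in\cK$. The norm of $a$ is a unit at every prime. It is not $-1$, because a prime congruent to $3$ modulo $4$ ramifies. Hence $a\in T(\Q)$ and $k\in T^c$, which gives the first two assertions. The last holds because $g$ acts by $-1$ on the identity component of $\Pic_F^0(\fm)$, which is divisible.
\end{proof}

The automorphism $g$ acts by $-1$ on $\Pic^0_F$, and taking $2^\infty$-torsion is exact on compact abelian Lie groups. So $\Theta_F$ is exact.

A \emph{$U$-group} will be a finite abelian $2$-group $H$ with a homomorphism $U\to H$. A subscript $U$ indicates maps that respect this structure. The group
\[
B^\fin_F=(1-g)\Cl_F(\fm)(2^\infty)
\]
is a $U$-group. By the lemma and the usual ray class group sequence, the map $U\to B^\fin_F$ has kernel $K_F$ and cokernel $2\Cl_F(2^\infty)$.

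\begin{proof}[Proof of Theorem \ref{thm:whole}]
For a set of fields of density $1$, the ramified primes $p\nmid m$ generate $(\Z/m)^\times$. Assume this, and write $\Pi=\Pic^0_F(\fm)(2^\infty)$ and $B=(1-g)\Pi$. Since $\bA^1_\Q=\Q^\times\hat\Z^\times$, we have a map
\[
j=(1-g,1+g)\colon\Pi\to B\times U_0 .
\]
For a ramified prime $p\nmid m$, take the id\`ele that is a uniformiser above $p$, is $\sqrt p$ at the infinite places, and is $1$ elsewhere. Its class is fixed by $g$, and twice its class is the image of $p^{-1}\in(\Z/m)^\times$. It follows that $j$ is surjective. In particular $2\Pi=B+U_0$, which is the last assertion.

The submodule $\Pi_1=B+U_R(2^\infty)$ is a pushout of $\Theta_F$, and $\Pi/\Pi_1\cong\Cl_F/2\Cl_F\cong\F_2^N$, say. The map $j$ induces a surjection $\Pi/\Pi_1\to(B\times U_0)/j(\Pi_1)$, whose target depends only on $\Theta_F$. Choose representatives $(b_i,z_i)$ of a basis of the target, and extend the list by zeros to length $N$. There are then $x_1,\dots,x_N\in\Pi$ that give a basis of $\Pi/\Pi_1$ and satisfy $j(x_i)=(b_i,z_i)$. So $\Pi$ is obtained from $\Pi_1$ by adjoining the $x_i$, subject to $2x_i=b_i+z_i$ and $gx_i=x_i-b_i$. This proves the other assertions.
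\end{proof}

\subsection{A counting problem}\label{sec:count}
Let $\Sigma$ be a finite set of places of $\Q$ containing $2$ and $\infty$, put $s=\#\Sigma$, and let $\ell\notin\Sigma$ be a prime. For each $v\in\Sigma$ fix $d_v\in\Q_v^\times/\Q_v^{\times2}$. Let $\cD$ be the set of square-free integers that are divisible by $\ell$ and lie in the class $d_v$ for all $v\in\Sigma$. We write its elements as $d=d_0n$. Here $d_0$ is the fixed integer that collects the sign and the prime factors in $\Sigma\cup\{\ell\}$.

Let $H$ be a finite abelian $2$-group, on which $-1$ acts by inversion. For each $v\in\Sigma$ fix a continuous homomorphism $\rho_v=(\phi_v,\chi_{d_v})\colon G_v\to H\rtimes\{\pm1\}$. For $d\in\cD$, let $N_H(d)$ be the number of continuous surjections $\rho=(\phi,\chi_d)\colon G_\Q\to H\rtimes\{\pm1\}$ such that
\begin{enumerate}[label=(\alph*)]
\item $\rho|_{G_v}=\rho_v$ for all $v\in\Sigma$;
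\item $\rho$ is unramified at all primes $p\notin\Sigma$ with $p\nmid d$;
\item $\rho(G_p)$ has order $2$ for all $p\mid n$;
\item $\phi(\tau_\ell)=0$.
\end{enumerate}

\begin{theorem}\label{thm:count}
The average of $N_H(d)$ over the $d\in\cD$ with $n\le X$ tends to $(\#H)^{-s}$ as $X\to\infty$.
\end{theorem}

The proof occupies Sections \ref{sec:linear}--\ref{sec:higher}.

\begin{corollary}\label{cor:moments}
For every $U$-group $H$, the average of $\#\Surj_U(B_F^\fin,H)$ over $\cF^\pm_X(A)$ tends to $(\#H)^{-u}$.
\end{corollary}
\begin{proof}
Sort the fields by the least ramified prime $\ell\equiv3\pmod4$ that does not divide $m$. The fields with no such prime below $Y$ have density tending to $0$ as $Y\to\infty$. So does their contribution to the average, by Cauchy--Schwarz, \eqref{eq:FK}, and the bound $\#\Hom(B_F^\fin,H)\ll(\#H)^{r_4(F)}$. We may therefore fix $\ell$. Let $\Sigma$ consist of $\infty$, the primes dividing $2m$, and the primes below $\ell$. We may then restrict to the fields $\Q(\sqrt d)$ with $d$ in one set $\cD$, on which $|D_F|/n$ is constant. We may also fix the maps $A_p\to\overline\Q_p$ induced by $\iota$, and these determine $\iota$.

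Let $\psi=(\psi_v)_v$ be the composite $T^c\to U\to H$. By Lemma \ref{lem:ideles}, we must count the continuous surjections $f\colon T(\bA)/T(\Q)\to H$ with $f|_{T_v^c}=\psi_v$ for all $v$. The condition at $\ell$ follows from the others. Indeed, $T_\ell$ is the product of $\{\pm1\}$ and a pro-$\ell$ group, and both $f$ and $\psi$ vanish on $-1\in T(\Q)$.

The map $1-g$ identifies $\bA_F^\times/F^\times\bA_\Q^\times$ with $T(\bA)/T(\Q)$. By class field theory, the maps $f$ therefore correspond to the homomorphisms $G_F\to H$ that vanish on the image of the transfer from $G_\Q$. These are exactly the restrictions of the homomorphisms $\rho=(\phi,\chi_d)$, and the value of $\phi$ at one element outside $G_F$ can be chosen freely and determines $\rho$. We make the choice (d). Then $f$ is surjective if and only if $\rho$ is, and the conditions on $f$ outside $\Sigma\cup\{\ell\}$ become (b) and (c).

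It remains to count the $\rho_v$ that are compatible with $\psi_v$, for $v\in\Sigma$. If $v$ does not split, there are $\#H$, by the local form of the previous paragraph. If $v$ splits, they are the extensions of $\psi_v$ to $T_v\cong\Q_v^\times$, so there are $\#H$ if $v$ is finite and one if $v=\infty$. Thus $\#\Surj_U(B_F^\fin,H)$ is a sum of $(\#H)^{s-u}$ numbers $N_H(d)$, with local data independent of $d$. Now apply Theorem \ref{thm:count}.
\end{proof}

\section{A linear system}\label{sec:linear}
In this section we write $N_H(d)$ as the number of solutions of a system of linear equations. We keep the notation of Section \ref{sec:count}. Until the end of Section \ref{sec:higher}, $X$ is large, $n=p_1\cdots p_r\le X$ is a product of primes $p_1<\dots<p_r$ outside $\Sigma\cup\{\ell\}$, and $d=d_0n$.

\subsection{Fox derivatives}
Let $P$ consist of $-1$ and the primes up to $X$. Let $G_X$ be the Galois group of the maximal $2$-extension of $\Q$ that is unramified at all primes greater than $X$. The $\chi_e$ with $e\in P$ form a basis of $\Hom(G_X,\{\pm1\})$. The $\tau_p$ for odd $p\in P$ can be completed, by elements $\tau_{-1}$ and $\tau_2$, to a dual system of generators of $G_X$. Let $\Phi$ be the free pro-$2$ group on symbols $\tau_e$, for $e\in P$, and let $\cR$ be the kernel of $\Phi\to G_X$. Every homomorphism $\Phi\to\{\pm1\}$ is trivial on $\cR$.

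Let $\Gamma$ be the maximal elementary abelian quotient of $\Phi$. Since $\Phi$ is free, for each $e\in P$ there is a unique continuous map $\partial_e\colon\Phi\to\Z_2[\Gamma]$ with
\[
\partial_e(\sigma\sigma')=\partial_e\sigma+\sigma\,\partial_e\sigma',\qquad\partial_e\tau_e=1,\qquad\partial_e\tau_{e'}=0\quad(e'\ne e).
\]
Define $\mu_{e,S}(\sigma)\in\Z_2$ by $\partial_e\sigma=\sum_{S\subset P}\mu_{e,S}(\sigma)\prod_{e'\in S}(\tau_{e'}-1)$.

Let $J=\Sigma\sqcup\{1,\dots,r\}$. Let $(e_j)_{j\in J}$ list $-1$ (for the place $\infty$), the primes in $\Sigma$, and $p_1,\dots,p_r$. We define a second index set $I=I_0\sqcup\{1,\dots,r\}$, and elements $\sigma_i\in\Phi$ and $\beta_i\in H$ for $i\in I$, as follows.
\begin{itemize}[leftmargin=*]
\item For each $v\in\Sigma$ choose elements of $G_v$ that give a basis of $G_v^{\rm ab}/2\cong\Q_v^\times/\Q_v^{\times2}$. They generate the maximal pro-$2$ quotient of $G_v$. There are $2s$ elements in all, and we index them by $I_0$. For $i\in I_0$, let $\beta_i$ be the value of $\phi_v$ on the $i$-th element, and let $\sigma_i$ be a lift to $\Phi$ of its image in $G_X$.
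\item For each odd prime $p\le X$ and each $\eta\in\{0,1\}$, choose any $\sigma_{p,\eta}\in\Phi$ whose image in $G_X$ is conjugate to $\Fr_p\tau_p^\eta$. For $1\le i\le r$ put $\beta_i=0$ and $\sigma_i=\sigma_{p_i,\eta_i}$, where $\eta_i$ is determined by $\chi_d(\sigma_i)=1$.
\end{itemize}
Let $P(d)\subset P$ be the set whose product is $d$. Let $M=M(d)$ be the $I\times J$ matrix with entries
\begin{equation}\label{eq:M}
M_{ij}=\chi_d(\partial_{e_j}\sigma_i)=\sum_{S\subset P(d)}(-2)^{\#S}\mu_{e_j,S}(\sigma_i)\in\Z_2 .
\end{equation}
Note that $\#I-\#J=s$. We call $x\in H^J$ \emph{generating} if its entries generate $H$.

\begin{proposition}\label{prop:linear}
For $d\in\cD$, and for every choice of the $\sigma_{p,\eta}$, the number of generating $x\in H^J$ with $Mx=\beta$ is $N_H(d)$.
\end{proposition}
\begin{proof}
Each $x\in H^J$ defines a homomorphism $\rho=(\phi,\chi_d)\colon\Phi\to H\rtimes\{\pm1\}$, with $\phi(\tau_{e_j})=x_j$ and with $\phi(\tau_e)=0$ for the other $e\in P$. We have $\phi(\sigma_i)=(Mx)_i$. Since $\rho(\tau_\ell)=(0,-1)$, the map $\rho$ is surjective if and only if $x$ is generating. Every homomorphism counted by $N_H(d)$ arises in this way.

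Suppose that $\rho$ factors through $G_X$. Then (b) and (d) hold. The equations indexed by $I_0$ are equivalent to (a). The others are equivalent to (c), since every element of $H\rtimes\{\pm1\}$ outside $H$ has order $2$. So it suffices to show that $Mx=\beta$ implies $\rho(\cR)=1$.

Suppose that the subgroup $Z=\rho(\cR)$ of $H$ is non-trivial. After dividing $H$ by a subgroup of index $2$ in $Z$, we may assume that $Z$ has order $2$, and is therefore central. The reduction $\bar\rho$ of $\rho$ modulo $Z$ factors through $G_X$, so it satisfies (a)--(c) modulo $Z$. The obstruction to lifting $\bar\rho$ to a homomorphism $G_\Q\to H\rtimes\{\pm1\}$ lies in $H^2(G_\Q,Z)=\mathrm{Br}(\Q)[2]$. It vanishes at $v\in\Sigma$, where $\rho_v$ is a lift. It vanishes at $p\mid n$, by (c) and because elements outside $H$ have order $2$. It also vanishes at all unramified primes. Thus it vanishes at every place other than $\ell$, and hence it is zero.

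Twisting a lift by $\chi_p$ for the primes $p>X$ at which it ramifies, we obtain a lift $\rho'$ that factors through $G_X$. On $\Phi$, the maps $\rho$ and $\rho'$ differ by a homomorphism $\Phi\to Z$, which is trivial on $\cR$. So $\rho(\cR)=1$, a contradiction.
\end{proof}

\subsection{The system modulo $2$}
Let $E\subset\Q^\times/\Q^{\times2}$ be generated by the $e_j$. We identify $x\in\F_2^J$ with $\prod_je_j^{x_j}\in E$, and we read valuations on $E$ modulo $2$. Put
\[
V=\{a\in E:(a,-d)_p=0\text{ for }p\mid n\},\qquad V'=\{b\in E:(b,d)_p=0\text{ for }p\mid n\},
\]
and $w(n)=\#V\cdot\#V'$. Let $\bar M$ be the reduction of $M$ modulo $2$.

\begin{lemma}\label{lem:kernels}
The rows of $\bar M$ indexed by $I_0$ record the classes of $a\in E$ at the places in $\Sigma$, and the row $i\in\{1,\dots,r\}$ is $a\mapsto(a,-d)_{p_i}$. There is an injective linear map $y\mapsto b$ from the left kernel of $\bar M$ to $V'$ such that $y_i=\ord_{p_i}b$ for $1\le i\le r$. Moreover $N_H(d)\le w(n)^{\log_2\#H}$, and $\sum_{n\le X}w(n)^N\ll_NX$ for every $N$.
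\end{lemma}
\begin{proof}
Row $i$ sends $a$ to the additive value of $\chi_a$ at $\sigma_i$. By local reciprocity this is $(a,c_i)_v$, for the relevant place $v$ and some $c_i\in\Q_v^\times/\Q_v^{\times2}$. For $i\in I_0$ the $c_i$ run through bases. For $v=p_i$, the class $c_i$ has odd valuation and satisfies $(d,c_i)_v=0$, so $c_i=-d$.

The space $\bigoplus_v\Q_v^\times/\Q_v^{\times2}$, summed over $v\in\Sigma$ and $v\mid n$, has dimension $2s+2r$. It contains $E$, which has dimension $s+r$ and is isotropic by Hilbert reciprocity. So $E$ is its own orthogonal complement. If $y\bar M=0$, then $\sum_iy_ic_i$ is therefore an element $b$ of $E$. At $p_i$ we have $b=(-d)^{y_i}$, which gives the second assertion.

The common kernel of the last $r$ rows on $H^J$ has order at most $(\#V)^{\log_2\#H}$, by induction along a composition series of $H$. This bounds $N_H(d)$. By R\'edei's criterion (see \cite{FK}), with $F=\Q(\sqrt d)$, exactly $2^{1+r_4(F)}$ positive square-free $b\mid D_F$ satisfy $(b,d)_v=0$ for all $v$. Hence $\#V'\ll2^{r_4(F)}$. Finally $\#V\le2^{2s}\#\ker\bar M\le2^s\#V'$, and we apply \eqref{eq:FK}.
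\end{proof}

\section{Quadratic residue symbols}\label{sec:two}
In this section we prove Theorem \ref{thm:count} when $2H=0$, and we show that $V$ and $V'$ are usually in general position. Let $k\ge0$ be minimal with $2^{k+1}H=0$.

\subsection{Regular integers}
Put $L=\log X$, and let $\alpha<\alpha'$ be large constants. Call an index $i\in\{1,\dots,r\}$, or the prime $p_i$,
\[
\text{\emph{small} if }p_i\le L^\alpha,\qquad\text{\emph{medium} if }L^\alpha<p_i\le L^{\alpha'},\qquad\text{\emph{large} if }p_i>Q_0=\exp(L^{1/100}).
\]
Let $r'$ be the number of medium indices, and $t$ the number of indices that are not large. We call $n$ \emph{regular} if
\[
\tfrac12\log L\le r\le2\log L,\qquad t\le r/25,\qquad r'\ge\tfrac12\log(\alpha'/\alpha),\qquad\prod_{i\text{ small}}p_i\le L^{\alpha'} .
\]
The \emph{type} of $n$ consists of $r$ and the sets of small, medium and large indices. Regular integers have $O((\log L)^4)$ types. The letter $\cN$ denotes the set of regular $n\le X$ of one type.

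A quantity is \emph{negligible} if it is $O(XL^{c_1-c_2\alpha})$, where $c_1,c_2>0$ depend only on $\Sigma$ and $H$. The implied constant here may depend on $\alpha$ and $\alpha'$. A sum of $O(1)^r$ negligible quantities for each type is again negligible. We fix $\alpha$ so large that all the negligible quantities below are $o(X)$.

We write $Y_1\approx Y_2$ if $\limsup_{X\to\infty}|Y_1-Y_2|/X$ tends to $0$ as $\alpha'\to\infty$. A set of integers is \emph{sparse} if its cardinality is $\approx0$. By Lemma \ref{lem:kernels} and Cauchy--Schwarz,
\begin{equation}\label{eq:sparse}
\text{the sum of $w(n)^N$ over a sparse set is $\approx0$, for every fixed $N$.}
\end{equation}
The irregular $n$ form a sparse set. For the first three conditions this follows from the Tur\'an--Kubilius inequality. For the last it follows from $\sum_{n\le X}\sum_{p\mid n,\,p\le L^\alpha}\log p\ll\alpha X\log L$.

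\subsection{Random symbols}
Let $\Lambda=\prod_p\Z_p^\times/\Z_p^{\times2}\cong\F_2^{s+1}$, the product over the primes in $\Sigma\cup\{\ell\}$. Let $\lambda_i=(\lambda_i^\Sigma,\lambda_i^\ell)\in\Lambda$ be the class of $p_i$. Then $\delta_i=[-1/p_i]$ is a non-zero linear function of $\lambda_i$. For $i<j$ put $\omega_{ij}=\omega_{ji}=[p_i/p_j]$. The \emph{symbol} of $n$ is
\[
(\lambda,\omega)\in\Omega=\Lambda^r\times\F_2^{r(r-1)/2}.
\]
By Dirichlet's theorem, every point of $\Omega$ is the symbol of some integer. For fixed $x\in\F_2^J$, with corresponding element $a\in E$, quadratic reciprocity gives
\begin{equation}\label{eq:hilbert}
(a,\pm d)_{p_i}=\sum_{1\le j\le r,\ j\ne i}(x_i+x_j)\,\omega_{ij}+(\text{a function of }\lambda).
\end{equation}

Call a coordinate of $\Omega$ \emph{free} if it involves a large index. For $\cE\subset\Omega$, let $\Pr_n(\cE)$ be the probability of landing in $\cE$ when the free coordinates of the symbol of $n$ are replaced by independent uniform ones. Call $\cE$ \emph{flat} if, for each $\lambda$, it is defined by affine equations in $\omega$.

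\begin{lemma}\label{lem:model}
If $\cE$ is flat, then the number of $n\in\cN$ with symbol in $\cE$ differs from $\sum_{n\in\cN}\Pr_n(\cE)$ by a negligible amount.
\end{lemma}
\begin{proof}
The set $\cE$ is a disjoint union of at most $(\#\Lambda)^r$ affine subspaces. So the absolute values of the Fourier coefficients of its indicator function sum to at most $(\#\Lambda)^r$. The characters that involve no free coordinate give $\Pr_n(\cE)$. It therefore suffices to show that every other character has negligible sum over $\cN$. Such a character has the form
\[
\prod_i\theta_i(\lambda_i)\prod_{(i,j)\in\mathcal L}(p_i/p_j),
\]
where the $\theta_i$ are characters of $\Lambda$ and $\mathcal L$ is a set of pairs $i<j$.

Suppose that $\mathcal L$ contains a pair with $j$ large and $i$ not small. Fix the primes other than $p_i$ and $p_j$, with product $n'$. What remains is a sum of $\xi(p_i)\xi'(p_j)(p_i/p_j)$ over $L^\alpha<p_i<p_j$ with $p_ip_j\le X/n'$, where $|\xi|,|\xi'|\le1$. Additive characters remove the condition $p_i<p_j$ at the cost of a factor $O(L)$. By \cite[Lemma 4]{HB}, the part of such a sum with $p_i\in(Y,2Y]$ and $p_j\in(Y',2Y']$ is $O(YY'\min(Y,Y')^{-1/32})$, uniformly in the bound on the product. Summing over dyadic ranges and over $n'$ gives $O(XL^{4-\alpha/32})$.

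Otherwise there is a large $j$ such that, once the other primes are fixed, our character is a constant times a non-principal Dirichlet character in $p_j$ of modulus $O(L^{\alpha'})$. The prime $p_j$ runs over an interval in $(Q_0,X/n']$, where $n'=n/p_j$. The Siegel--Walfisz theorem bounds the sum over $p_j$ by $O(L^{-\alpha}X/n')$, and we sum over $n'$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\xi_1,\dots,\xi_r\in W=\F_2^h$, and suppose that the $\xi_j$ with $j$ large span $W$ affinely. Let the free $\omega_{ij}$ vary, and set the others to zero. Then the vector $Z\in W^r$ given by $Z_i=\sum_{j\ne i}(\xi_i+\xi_j)\omega_{ij}$ runs over the subspace
\[
\Big\{Z:\sum_iZ_i=0,\ \sum_i\xi_i\wedge Z_i=0\Big\},
\]
which has codimension $h+\binom h2$.
\end{lemma}
\begin{proof}
After translating the $\xi_i$, we may choose large indices $j_0,\dots,j_h$ such that $\xi_{j_0}=0$ and $\xi_{j_1},\dots,\xi_{j_h}$ is a basis. A family $(y_i)$ of linear forms on $W$ annihilates all the vectors $Z$ if and only if
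\[
(y_i+y_j)(\xi_i+\xi_j)=0\qquad\text{for all $i$ and all large $j$.}
\]
For every linear form $y_0$ and every alternating form $\langle\ ,\ \rangle$, the family $y_i=y_0+\langle\xi_i,\cdot\rangle$ is a solution, and these solutions are distinct. We must show that there are no others. For any solution, the matrix $((y_{j_\nu}+y_{j_0})(\xi_{j_{\nu'}}))_{1\le\nu,\nu'\le h}$ is alternating. Subtracting one of our solutions, we may assume that $y_{j_0}=\dots=y_{j_h}=0$. Then each $y_i$ vanishes on the vectors $\xi_i+\xi_{j_\nu}$, which span $W$.
\end{proof}

\subsection{General position}
We call a regular $n$ \emph{generic} if
\begin{enumerate}[label=(G\arabic*)]
\item for no $a\ne1$ in $V$ or in $V'$ is $\ord_{p_j}a$ constant as $j$ runs over the large indices;
\item every pair consisting of a linear form on $V$ and one on $V'$ equals $(\ord_{p_i}|_V,\ord_{p_i}|_{V'})$ for more than $k$ medium indices $i$.
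\end{enumerate}

\begin{proposition}\label{prop:generic}
The integers that are not generic form a sparse set.
\end{proposition}
\begin{proof}
Let $x,y\in\F_2^J$ correspond to $a,b\in E$. By \eqref{eq:hilbert}, the conditions $a\in V$ and $b\in V'$ are flat, separately and together. By Lemma \ref{lem:model} we may therefore compute union bounds using $\Pr_n$. We discard three kinds of event.

\emph{Case 1: $a\in V$, where $a\neq1$ and $x_j$ is constant on the large indices.} One of $c=a$ and $c=ad$ has no large prime factor. It is not a square, since $\ell$ divides $d$ but not $a$. For large $j$ we have $(a,-d)_{p_j}=[c/p_j]$, and these symbols are independent and uniform. There are $O(2^t)$ such $x$, so the total probability is $O(2^{2t-r})=o(1)$. The same applies to $b\in V'$, with $c=b$ or $c=-bd$. This deals with (G1).

\emph{Case 2: $(a,b)\in V\times V'$, where $x_j+y_j$ is constant on the large indices and $x_j$ is not.} One of $c=ab$ and $c=-abd$ has no large prime factor. For large $j$ we have
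\[
0=(a,-d)_{p_j}+(b,d)_{p_j}=[(-1)^{x_j}c/p_j].
\]
Fix $c$ and the entries of $x$ outside the large indices, in $O(4^t)$ ways. The displayed conditions are independent for different $j$. For each $j$, their probabilities for $x_j=0$ and $x_j=1$ add up to at most $3/2$. They involve no $\omega_{ij}$ with both indices large. Given all the other coordinates, the probability that $a\in V$ is at most $2^{1-(r-t)}$, by Lemma \ref{lem:rank} applied to the large indices alone. The total probability is therefore $O(4^t(3/4)^{r-t})=o(1)$.

\emph{Case 3: $(a,b)\in V\times V'$ is any remaining pair other than $(1,1)$, and}
\begin{equation}\label{eq:bias}
\Big|\sum_{i\text{ medium}}(-1)^{x_i+y_i}\Big|>r'^{\,3/4}.
\end{equation}
Either one of $x,y$ is zero and the other is non-constant on the large indices, or the $(x_j,y_j)$ with $j$ large span $\F_2^2$ affinely. By Lemma \ref{lem:rank}, each pair has probability $O(2^{-r})$, respectively $O(4^{-r})$. By Chebyshev's inequality, the number of pairs satisfying \eqref{eq:bias} is $O(2^rr'^{-1/2})$, respectively $O(4^rr'^{-1/2})$. The total probability is $O(r'^{-1/2})$, with a constant depending only on $s$.

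Since $r'\ge\frac12\log(\alpha'/\alpha)$, we have discarded a sparse set. By Lemma \ref{lem:kernels}, the set on which $w(n)>r'^{\,1/8}$ is also sparse. For the remaining $n$, Fourier inversion on $V\times V'$ shows that each pair of linear forms occurs for at least $r'/w(n)-r'^{\,3/4}$ medium indices. This exceeds $k$ when $\alpha'$ is large.
\end{proof}

\subsection{Groups of exponent $2$}
\begin{proposition}\label{prop:base}
Theorem \ref{thm:count} holds for $H=\F_2^h$.
\end{proposition}
\begin{proof}
Fix a type. A vector $x\in H^J$ has coordinates $x^\nu\in\F_2^J$, which correspond to elements $a_\nu\in E$, for $1\le\nu\le h$. Let $\cE_x$ be the flat event that $d\in\cD$ and $\bar Mx=\beta$. It says that $d$ and the $a_\nu$ have prescribed classes at the places in $\Sigma$, and that all the symbols $Z_i^\nu=(a_\nu,-d)_{p_i}$ vanish.

Suppose that $x$ is generating but that its entries at the large indices do not span $H$ affinely. Then $\cE_x$ contradicts (G1). By Proposition \ref{prop:generic} and \eqref{eq:sparse}, we may ignore these $x$. For the other generating $x$, Lemma \ref{lem:rank} gives $\Pr_n(\cE_x)=O(2^{-hr})$. So we may also ignore the $o(2^{hr})$ of them that omit some value of $H$ on the large indices. The prescribed signs and valuations determine $x_j$ for $j\in\Sigma$. This leaves $(1+o(1))2^{hr}$ vectors, and we compute $\Pr_n(\cE_x)$ for each of them.

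The conditions at $\Sigma$ prescribe the values of $\sum_i\lambda_i^\Sigma$ and of the $\sum_ix_i^\nu\lambda_i^\Sigma$. Assume that they hold. Writing each $a_\nu$ at $p_i$ as a power of $d$ times a unit, we find
\[
(a_\nu,a_{\nu'})_{p_i}=x_i^\nu Z_i^{\nu'}+x_i^{\nu'}Z_i^\nu+x_i^\nu x_i^{\nu'}\delta_i .
\]
Hilbert reciprocity for $(a_\nu,-d)$ and for $(a_\nu,a_{\nu'})$ now gives
\begin{align*}
\sum_iZ_i^\nu&=\text{constant}+\sum_ix_i^\nu\lambda_i^\ell,\\
\sum_i\big(x_i^\nu Z_i^{\nu'}+x_i^{\nu'}Z_i^\nu\big)&=\text{constant}+\sum_ix_i^\nu x_i^{\nu'}\delta_i\qquad(\nu<\nu').
\end{align*}
By Lemma \ref{lem:rank}, the probability that $Z=0$, given $\lambda$, is $2^{h+\binom h2-hr}$ if all the right hand sides vanish, and is $0$ otherwise.

In all, we have imposed $s+h(s+1)+\binom h2$ affine conditions on $\lambda$. They are independent in the free coordinates, because the functions $1$, $x^\nu$ and $x^\nu x^{\nu'}$ for $\nu<\nu'$ are linearly independent on the large indices. Hence $\Pr_n(\cE_x)=2^{-s-hs-hr}$. Summing over $x$ and over the types, and using Lemma \ref{lem:model} and \eqref{eq:sparse}, we obtain
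\[
\sum_{n\le X,\ d\in\cD}N_H(d)\approx2^{-s-hs}\sum_{n\le X}1 .
\]
Neither side depends on $\alpha'$, so the difference is $o(X)$. Dividing by the same formula for $h=0$ completes the proof.
\end{proof}

\section{Higher powers of $2$}\label{sec:higher}
In this section we complete the proof of Theorem \ref{thm:count}. We assume that $H$ has exponent $2^{k+1}$ with $k\ge1$.

\subsection{Cancellation}
Proposition \ref{prop:linear} holds for every choice of the $\sigma_{p,\eta}$, so we may choose them independently at random. We conjugate $\Fr_p\tau_p^\eta$ by a Haar-random element of $G_X$, and we take a Haar-random preimage in $\Phi$.

Fix a type. Call $(x,y)\in H^J\times(H^\vee)^I$ \emph{good} if there are a large index $i_*$ and distinct medium indices $i_0,\dots,i_k$ such that
\begin{equation}\label{eq:good}
2^ky_{i_\nu}=0\ \ (0\le\nu\le k),\qquad2^kx_{i_\nu}=0\ \ (1\le\nu\le k),\qquad2^ky_{i_*}(x_{i_0})\ne0 .
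\end{equation}

\begin{proposition}\label{prop:cancel}
If $(x,y)$ is good, then the expected absolute value of
\[
\sum_{n\in\cN,\ d\in\cD}\mathbf e\big(y(M(d)x)\big)
\]
is negligible.
\end{proposition}

We first isolate the arithmetic input. For a tuple $z=(z_0,\dots,z_k)$ of distinct primes, write $\mu(z;\sigma)$ for $\mu_{z_0,\{z_1,\dots,z_k\}}(\sigma)$ modulo $2$. Given two tuples $z^0,z^1$ and $\gamma\in\{0,1\}^{k+1}$, write $z^\gamma=(z_0^{\gamma_0},\dots,z_k^{\gamma_k})$.

\begin{lemma}\label{lem:cheb}
Let the entries of $z^0$ and $z^1$ be $2k+2$ distinct odd primes of size $O(L^{\alpha'})$, and put $\Psi(\sigma)=\prod_\gamma(-1)^{\mu(z^\gamma;\sigma)}$. Let $Q_0<Q\le X$ and $\eta\in\{0,1\}$. Then the expected absolute value of $\sum_{Q_0<q\le Q}\Psi(\sigma_{q,\eta})$, summed over primes $q$, is $O(QL^{-\alpha})$.
\end{lemma}
\begin{proof}
Put $c_0=\tau_{z_0^0}$ and $c_\nu=\tau_{z^0_\nu}c_{\nu-1}\tau_{z^0_\nu}^{-1}c_{\nu-1}^{-1}$ for $1\le\nu\le k$. For $e\in\{z_0^0,z_0^1\}$ we have $\partial_ec_\nu=(\tau_{z^0_\nu}-1)\partial_ec_{\nu-1}$. Hence $\partial_ec_k$ is $\prod_{\nu=1}^k(\tau_{z^0_\nu}-1)$ for $e=z_0^0$, and is $0$ for $e=z_0^1$. As $c_k$ is trivial in $\Gamma$, we have $\partial_e(c_k\sigma)=\partial_ec_k+\partial_e\sigma$. So replacing $\sigma$ by $c_k\sigma$ changes the sign of the factor of $\Psi$ with $\gamma=0$, and of no other. It follows that $\Psi$ has mean zero on $\Phi$.

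Let $\Gamma_0$ be the quotient of $\Gamma$ by the $\tau_e$ with $e$ not among our $2k+2$ primes. The function $\Psi$ factors through the homomorphism
\[
\Phi\to\F_2[\Gamma_0]^2\rtimes\Gamma_0,\qquad\sigma\mapsto(\partial_{z_0^0}\sigma,\partial_{z_0^1}\sigma,\sigma).
\]
Its kernel $\Phi_0$ has index bounded in terms of $k$, and contains all those $\tau_e$. So $\Phi/\Phi_0\cR$ is the Galois group of a number field $F'$ of bounded degree, in which only $2$ and our $2k+2$ primes can ramify. Its absolute discriminant $\Delta$ is at most $L^{O(\alpha')}$. Averaging $\Psi$ over cosets of $\cR$ and over conjugation gives a class function $\bar\Psi$ on $\mathrm{Gal}(F'/\Q)$, of mean zero and bounded by $1$. For $q>Q_0$, the expected value of $\Psi(\sigma_{q,\eta})$ is $\bar\Psi(\Fr_q)$.

By the effective Chebotarev theorem \cite[Theorem 1.3]{LO}, for $\log Y\ge10[F':\Q](\log\Delta)^2$ we have
\[
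\sum_{q\le Y,\ q\nmid\Delta}\bar\Psi(\Fr_q)\ll\Li(Y^{\beta_0})+Y\exp(-c\sqrt{\log Y}),
\]
with constants depending only on the degree. The first term occurs only if $\zeta_{F'}$ has an exceptional zero $\beta_0$, which is real and simple. By \cite[Theorem 3]{Stark}, such a zero is a zero of the zeta function of a quadratic subfield. Siegel's theorem then gives $1-\beta_0\gg L^{-1/200}$. So the sum is $O(YL^{-\alpha})$ for $Y\ge Q_0$.

The random sum in the lemma therefore has expected value $O(QL^{-\alpha})$. Its terms are independent, so its variance is at most $Q$. The result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Split the sum according to $(\eta_i)\in\{0,1\}^r$. The condition that a given vector belongs to $d$ is detected by $\prod_i\frac12(1+\chi_d(\sigma_{p_i,\eta_i}))$. Expand this product, and detect the condition $d\in\cD$ by Dirichlet characters. We obtain $O(4^r)$ sums. In each of them $\sigma_i$ depends only on $p_i$. Since $\chi_d=\chi_{d_0}\prod_j\chi_{p_j}$, the extra weight is a product of signs, each depending on at most two of the primes $p_i$.

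Consider one such sum. Put $z_\nu=p_{i_\nu}$, $q=p_{i_*}$ and $\eta=\eta_{i_*}$, and fix the other primes, with product $n'$. By \eqref{eq:M},
\[
y(Mx)=\sum_{i\in I}\sum_{j\in J}\sum_{S\subset P(d)}(-2)^{\#S}\mu_{e_j,S}(\sigma_i)\,y_i(x_j).
\]
We label the primes in $S$ by their indices. The terms with $\#S>k$ vanish. Each term depends only on the primes with indices $i$ and $j$ and those in $S$. A non-zero term can therefore involve all $k+2$ variables $z_0,\dots,z_k,q$ only if $\#S=k$ and these primes are exactly those variables. By \eqref{eq:good}, we must then have $i=i_*$ and $j=i_0$, and the term is $\frac12\mu(z;\sigma_{q,\eta})$. Every other term omits a variable. Since $k+2\ge3$, so does each of the extra signs, and so does each condition defining $\cN$ other than $n\le X$.

Restrict each $z_\nu$ to a range $(Y_\nu,2Y_\nu]$ with $L^\alpha\le Y_\nu\le L^{\alpha'}$. Put $Y=\prod_\nu Y_\nu$ and $Q=X/(n'Y)$. Our sum becomes
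\[
\mathcal T=\sum_z\ \sum_{Q_0<q\le X/(n'z_0\cdots z_k)}(-1)^{\mu(z;\sigma_{q,\eta})}f(z)\prod_{\nu=0}^kf_\nu(z,q).
\]
Here $|f|,|f_\nu|\le1$, the function $f$ is supported on tuples of distinct primes, and $f_\nu$ does not depend on $z_\nu$. For fixed $q$, we apply Cauchy--Schwarz $k+1$ times, each time doubling one variable $z_\nu$ and removing $f_\nu$; this is the box norm inequality. We then apply H\"older's inequality in $q$ and exchange the order of summation. This gives
\[
\Big|\frac{\mathcal T}{QY}\Big|^{2^{k+1}}\ll\frac1{QY^2}\sum_{z^0,z^1}\Big|\sum_{Q_0<q\le Q(z^0,z^1)}\ \prod_\gamma(-1)^{\mu(z^\gamma;\sigma_{q,\eta})}\Big| .
\]
The outer sum is over the pairs for which every $z^\gamma$ is a tuple of distinct primes in the given ranges. The number $Q(z^0,z^1)\le Q$ is the least of the $2^{k+1}$ upper limits for $q$.

The pairs whose $2k+2$ entries are not distinct contribute $O(L^{-\alpha})$ to the right hand side. By Lemma \ref{lem:cheb}, the others have expected contribution $O(L^{-\alpha})$. So the expected value of $|\mathcal T|$ is $O(L^{-\alpha/2^{k+1}}X/n')$. Summing over $n'$ and the dyadic ranges proves the proposition.
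\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem \ref{thm:count}]
We use induction on $k$, starting from Proposition \ref{prop:base}. Put $H_0=2^kH$, and give $H/H_0$ the local data induced by the $\rho_v$. By Proposition \ref{prop:linear},
\begin{equation}\label{eq:fourier}
N_H(d)=(\#H)^{-\#I}\sum_{x\text{ generating}}\ \sum_{y\in(H^\vee)^I}\mathbf e\big(y(Mx-\beta)\big).
\end{equation}
Group the pairs $(x,y)$ into cosets of $H_0^J\times H^\vee[2^k]^I$, which we call blocks. Since $H_0\subset2H$, the vectors $2^kx$ and $2^ky$ are constant on a block, and so are the properties of being generating and of being good. The group $H^\vee[2^k]$ is the annihilator of $H_0$. Hence a block contributes zero to \eqref{eq:fourier} unless
\begin{equation}\label{eq:block}
Mx\equiv\beta\pmod{H_0}\qquad\text{and}\qquad y(Mx')=0\text{ for all }x'\in H_0^J .
\end{equation}
In that case it contributes $(\#H_0)^{-s}\mathbf e(y(Mx-\beta))$. In particular, the blocks with $2^ky=0$ contribute $(\#H_0)^{-s}N_{H/H_0}(d)$ in total.

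Suppose that \eqref{eq:block} holds. For each $\theta\in H^\vee[2]$, the vector $(\theta(x_j))_j$ defines an element $a_\theta\in V$. If $\theta\ne0$, then $a_\theta\ne1$, because $x$ is generating. For each $\xi\in H_0$, the vector $(y_i(\xi))_i$ lies in the left kernel of $\bar M$, and so defines an element $b_\xi\in V'$ by Lemma \ref{lem:kernels}. By that lemma, at most $w(n)^{O(1)}$ blocks satisfy \eqref{eq:block}.

We claim that if $n$ is generic, then every block that satisfies \eqref{eq:block} and has $2^ky\ne0$ is good. Indeed, some $b_\xi$ is non-trivial, so by (G1) it is divisible by a large prime $p_{i_*}$. Then $\theta=2^ky_{i_*}$ is a non-zero element of $H^\vee[2]$. By (G2), there is a medium index $i_0$ such that $\ord_{p_{i_0}}$ vanishes on $V'$ but not on $a_\theta$. There are also distinct medium indices $i_1,\dots,i_k$ whose valuations vanish on both $V$ and $V'$. These indices satisfy \eqref{eq:good}, as claimed.

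Now sum \eqref{eq:fourier} over the regular $n$ with $d\in\cD$, and take expected values. The good pairs, of which there are $O(1)^r$ for each type, make a negligible contribution by Proposition \ref{prop:cancel}. The other pairs with $2^ky\ne0$ contribute only when $n$ is not generic, and then at most $w(n)^{O(1)}$. By Proposition \ref{prop:generic} and \eqref{eq:sparse}, which also disposes of the irregular $n$, we obtain
\[
\sum_{n\le X,\ d\in\cD}N_H(d)\approx(\#H_0)^{-s}\sum_{n\le X,\ d\in\cD}N_{H/H_0}(d).
\]
Neither side depends on $\alpha'$, so the difference is $o(X)$. The induction hypothesis for $H/H_0$ completes the proof.
\end{proof}

\section{From moments to equidistribution}\label{sec:moments}
In this section we deduce the remaining results of the introduction from Corollary \ref{cor:moments}.

\begin{proposition}\label{prop:law}
Let $B_0$ be a $U$-group, let $K$ be the kernel of $U\to B_0$, and put $\kappa=\dim_{\F_2}K[2]$. The density of the pairs $(F,\iota)$ for which $B_F^\fin\cong B_0$ as $U$-groups is
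\begin{equation}\label{eq:law}
\frac{\prod_{i\ge1}(1-2^{\kappa-u-i})}{(\#B_0)^u\cdot\#\Aut_UB_0}.
\end{equation}
\end{proposition}
\begin{proof}
For a $U$-group $B$, let $S_j(B)$ be the number of pairs $(\phi,N)$ with $\phi\in\Surj_U(B,B_0)$ and with $N\subset\ker\phi$ a subgroup such that $(\ker\phi)/N\cong\F_2^j$. For $h\ge1$, the Gaussian binomial coefficients satisfy
\[
\sum_{j=0}^{j_0}(-1)^j2^{\binom j2}\binom hj_2=(-1)^{j_0}2^{\binom{j_0+1}2}\binom{h-1}{j_0}_2 .
\]
Apply this with $h$ the rank of $\ker\phi$. It shows that the partial sums of $\sum_j(-1)^j2^{\binom j2}S_j(B)$ are alternately upper and lower bounds for the number of $U$-isomorphisms $B\to B_0$.

Let $H$ run over one extension of $B_0$ by $\F_2^j$ from each class in $\Ext^1_\Z(B_0,\F_2^j)$, equipped in all possible ways with a lift of $U\to B_0$. Then
\[
S_j(B)=\frac{\sum_H\#\Surj_U(B,H)}{\#\GL_j(\F_2)\cdot\#\Hom(B_0,\F_2^j)} .
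\]
A lift exists precisely for the classes in the kernel of $\Ext^1_\Z(B_0,\F_2^j)\to\Ext^1_\Z(U,\F_2^j)$, and there are then $\#\Hom(U,\F_2^j)$ lifts. The cokernel of this map is $\Ext^1_\Z(K,\F_2^j)$, of order $2^{j\kappa}$. Since $\Hom$ and $\Ext^1_\Z$ of two finite abelian groups have the same order, the sum has $2^{j\kappa}\#\Hom(B_0,\F_2^j)$ terms. By Corollary \ref{cor:moments}, the average of $S_j(B_F^\fin)$ therefore tends to $(\#B_0)^{-u}2^{j(\kappa-u)}/\#\GL_j(\F_2)$. The result now follows from Euler's identity
\[
\sum_{j\ge0}\frac{(-1)^j2^{\binom j2}z^j}{\#\GL_j(\F_2)}=\prod_{i\ge1}(1-2^{-i}z),
\]
in which the series converges for all $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
The expression \eqref{eq:law} vanishes if $\kappa>u$. Otherwise, the $U$-groups $B_0$ with kernel $K$ and cokernel isomorphic to $C_0$ correspond to the $\Aut C_0$-orbits $O$ in $\Ext^1_\Z(C_0,U/K)$. We have
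\[
\#\Aut_UB_0=\#\Hom(C_0,U/K)\cdot\#\Aut C_0/\#O .
\]
With $\varphi$ denoting Euler's function, \eqref{eq:law} is therefore equal to
\begin{equation}\label{eq:product}
\frac{\prod_{i>u}(1-2^{-i})}{(\#C_0)^u\cdot\#\Aut C_0}\cdot\Big(\frac{\varphi(\#K)}{\#U}\Big)^u\cdot\frac{\#O}{\#\Ext^1_\Z(C_0,U/K)} .
\end{equation}
Each factor is a probability distribution, the first by \cite{CL}. So the densities \eqref{eq:law} sum to $1$, and they may consequently be summed over arbitrary sets of $U$-groups. All four assertions can now be read off from \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first identify $\bP^\pm$ with the distribution \eqref{eq:law}. For the sign $-$, an element of $\cG^-$ is a $U$-group with $K=0$, and the identification is immediate.

For the sign $+$, the middle term of a compact sequence has the form $\R/\Z\times B_0$. The embedding of $U$ is $(\theta,\psi)$, where $\psi$ makes $B_0$ a $U$-group and $\theta\in U^\vee$ is injective on $K=\ker\psi$. Fix the $U$-group $B_0$. The number of such $\theta$ is $\#U$, $\frac12\#U$ or $0$, according as $\kappa=0$, $\kappa=1$ or $\kappa\ge2$. The isomorphism classes of sequences are the orbits on this set of the group of automorphisms of $\R/\Z\times B_0$ that induce an element of $\Aut_UB_0$. The stabilisers are the automorphism groups of the sequences. The acting group has order $2\cdot\#B_0\cdot\#\Aut_UB_0$, so the total weight attached to $B_0$ is a constant multiple of \eqref{eq:law}.

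Any two such $\theta$ are related by $\theta'=c\theta+\xi\circ\psi$, with $c$ odd and $\xi\in B_0^\vee$. They therefore give isomorphic sequences of $2^\infty$-torsion subgroups. Conversely, one recovers $B_0$ from the torsion sequence by dividing its middle term by the maximal divisible subgroup. So $\cG^+$ is in bijection with the set of isomorphism classes of $U$-groups with $\kappa\le1$. Under this bijection $\bP^+$ is \eqref{eq:law}, and $\Theta_F$ corresponds to $B_F^\fin$.

Proposition \ref{prop:law} thus gives the theorem for indicator functions of points. Since the limit is a probability measure, the theorem follows for bounded $f$. The $2$-torsion of the right hand term of $\Theta_F$ has order at most $2^{1+r_4(F)}$. By \eqref{eq:FK}, the values $f(\Theta_F)$ of any $f$ as in the theorem therefore have bounded mean square, and the general case follows by truncation.
\end{proof}

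\begin{proof}[Proof of Corollary \ref{cor:units}]
For (1), take $m=p$ and let $\fm_\infty$ consist of both real places. The elements of norm $1$ in $R^\times$ form a cyclic group of order $p-\chi$. Giving them positive signs identifies its $2$-Sylow subgroup with $U$. For fields in our family $\epsilon_F$ is totally positive, so the assertion follows from Theorem \ref{thm:cons}(2).

For (2), take $m=2^j$ and $\fm_\infty$ empty, and fix $A=\Q_2(\sqrt d)$. The class of a unit $x+y\sqrt d$ in $R^\times/(\Z/2^j)^\times$ is given by $y/x$ modulo $2^j$. On the elements of norm $1$ in $\Z_2[\sqrt d]$, the ratio $y/x$ takes exactly the values in $2\Z_2$. So the condition $2^j\mid y$ defines a subgroup of index $2^{j-1}$ in $U$. By Theorem \ref{thm:cons}(2), this subgroup contains $K_F$ with density $2^{1-j}$. Subtracting the same statement for $j+1$ gives the result.
\end{proof}

\end{document}
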